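# Beyond the Iwaniec–Sarnak exponent for sup-norms of arithmetic eigenfunctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Iwaniec and Sarnak proved in 1995 that an $L^2$-normalised Hecke–Maass form with spectral parameter $T$ is bounded by $T^{5/12+\varepsilon}$. We lower the exponent unconditionally on the modular surface, on compact Shimura curves and on the sphere. A Liouville–Green approximation turns the geometric side of the amplified pre-trace formula into an exponential sum over pairs of Hecke points. We show that almost all of these points fall into short, equally parametrised sequences along smooth arcs. Vinogradov's mean value theorem then gives cancellation.

## 1. Introduction

We consider three cases, each consisting of a quaternion order $\mathcal O$ and a surface $S$.

- **(M)** $\mathcal O=M_2(\mathbb Z)$ and $S=\mathbb H$.
- **(C)** $\mathcal O$ is an Eichler order in an indefinite quaternion division algebra over $\mathbb Q$, and $S=\mathbb H$.
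- **(S)** $\mathcal O=\mathbb Z+2\mathbb Zi+2\mathbb Zj+2\mathbb Zk$ in Hamilton's quaternions, acting by rotations on $S=S^2$.

Let $\mathcal O(n)$ be the set of elements of reduced norm $n$, and let $\Gamma=\mathcal O(1)$. In case (S) we have $\Gamma=\{\pm1\}$, so $\Gamma\backslash S=S^2$. The Hecke operators are
$$\mathsf T_nf(z)=n^{-1/2}\sum_{\gamma\in\Gamma\backslash\mathcal O(n)}f(\gamma z).$$
We use them only when every prime factor of $n$ is $1 \bmod 4$ and coprime to the discriminant of $\mathcal O$.

Let $\phi$ be an $L^2$-normalised joint eigenfunction on $\Gamma\backslash S$ of these operators and of the Laplacian $\Delta\ge0$. Write its Laplace eigenvalue as $T^2+\frac14$ on $\mathbb H$ and as $T^2-\frac14$ on $S^2$, and assume $T\ge1$.

**Previous results.** The general local bound is $\|\phi\|_\infty\ll T^{1/2}$. Iwaniec and Sarnak [IS] proved
$$\|\phi\|_\infty\ll T^{5/12+\varepsilon}$$
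in cases (M) and (C), and VanderKam [Va] obtained the same exponent on the sphere. Lowering this exponent has remained an open problem; see [AT, §1.2] and the recent account in [HH].

Better exponents are known under extra hypotheses or for special functions. The exponent $3/8$ holds on compact sets under an unproved lower bound for Hecke eigenvalues [IS, Remark 1.6]. It also holds for dihedral forms [Hu] and for almost all forms [Ju]. For Eisenstein series on compact sets, Young [Yo] obtained $3/8$ and Blomer [Bl] obtained $1/3$.

**Theorem.** *For every $\phi$ as above and every $\varepsilon>0$,*
$$\|\phi\|_\infty\ll_{\mathcal O,\varepsilon}T^{5/12-\delta+\varepsilon},\qquad 
\delta=\begin{cases}1/20736&\text{in case (M)},\\ 1/45144&\text{in cases (C) and (S)}.\end{cases}$$

In case (M) the supremum is over the whole modular surface, including the cusp. The saving is small and has not been optimised. The conjectured bound $T^\varepsilon$ on compact subsets of hyperbolic surfaces remains open.

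**Method.** Balkanova and Frolenkov [BF], following Kuznetsov, start from an exact formula for a twisted second moment of $L$-functions. They approximate its hypergeometric kernel uniformly by the Liouville–Green method and then exploit the resulting oscillation. Our treatment of the twisted second moment of point values $\phi(z)$ has a similar outline and uses the Liouville–Green method in Lemma 1. Here the exact formula is the pre-trace formula, and the kernel is built from solutions of the same Legendre equation.

With an amplifier supported on squares of primes of size $L$, the argument of [IS] gives $|\phi(z)|^2\ll T^\varepsilon(T/L+T^{1/2}L^2)$. The second term comes from bounding an oscillatory sum over pairs of Hecke points by absolute values. We save a power in this sum. The new ingredients are a covering of the Hecke points by "strings" (Proposition 5) and an estimate along one string with arbitrary bounded coefficients (Proposition 6).

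## 2. Notation and quoted results

Implied constants may depend on $\mathcal O$, and $T$ is large. We write $A\lessapprox B$ if $A\ll_\varepsilon T^\varepsilon B$ for all $\varepsilon>0$. Put $D=12$ in case (M) and $D=18$ otherwise, and set
$$Q=T^\delta,\quad L=T^{1/6}Q^2,\quad \rho=Q^{-4},\quad r_0=T^{-1/18},\quad \tau=T^{-1/D}Q^2,\quad H=\big\lfloor T^{\frac1{D(D+1)}}Q^{-6}\big\rfloor .$$
Then $H\ge Q^{100}$ and
$$T^{1/2}L^3=TQ^6,\qquad T\tau^D=Q^{2D},\qquad H\tau\asymp T^{-1/(D+1)}Q^{-4}.\tag{1}$$
The value of $\delta$ is chosen so that
$$\max\big(T^{-1/(D+1)},r_0\big)=Q^{-6D(D+4)}.\tag{2}$$
Let $\mathcal P$ be the set of primes $p\equiv1\pmod 4$ in $[L,2L]$.

Write $d(\cdot,\cdot)$ for the distance on $S$ and $B(w,r)$ for a ball. In case (M) put $\operatorname{ht}(w)=\max_{\gamma\in\Gamma}\operatorname{Im}\gamma w$. Otherwise put $\operatorname{ht}(w)=1$.

We use the following known results.

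**(F1) Hecke algebra** ([IS], [LPS]). The operators $\mathsf T_n$ are self-adjoint and satisfy $\mathsf T_m\mathsf T_n=\sum_{g\mid(m,n)}\mathsf T_{mn/g^2}$. For $p\in\mathcal P$ we have $\mathcal O(p^2)=\mathcal O(p)\mathcal O(p)$ and $|\Gamma\backslash\mathcal O(p^2)|=p^2+p+1$.

**(F2) Pre-trace formula** ([Iw]; on $S^2$, the addition theorem). If $k$ is a smooth compactly supported radial kernel with spherical transform $h$, then
$$\sum_{\gamma\in\Gamma/\pm1}k(d(\gamma z,w))=\int h(t_f)f(z)\overline{f(w)}\,df .$$
The integral runs over a spectral resolution by joint eigenfunctions $f$, including Eisenstein series in case (M). We write $t_f$, $\Lambda_f$ and $\lambda_f(n)$ for the spectral parameter, Laplace eigenvalue and Hecke eigenvalues of $f$.

**(F3) Hecke eigenvalues on average.** Every nonconstant $f$ in this resolution satisfies
$$\sum_{p\in\mathcal P}|\lambda_f(p)|^2\ll_\varepsilon L^{1+\varepsilon}(1+\Lambda_f)^\varepsilon .$$
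For Maass forms this is Iwaniec's Rankin–Selberg bound [DFI, §19], combined with the Jacquet–Langlands correspondence in case (C). For Eisenstein series $|\lambda_f(p)|\le2$, and the same holds on the sphere by [LPS].

**(F4) The cusp** ([Te, §3]). In case (M), $\phi(z)\lessapprox (T/\operatorname{ht}z)^{1/2}+T^{1/6}$.

**(F5) Vinogradov's mean value theorem** ([BDG]). Let $e(x)=e^{2\pi ix}$ and $m=D(D+1)$. If $|a_n|\le1$, then
$$\int_{[0,1]^D}\Big|\sum_{|n|\le H}a_ne(\vartheta_1n+\dots+\vartheta_Dn^D)\Big|^m d\vartheta\ll_\varepsilon H^{m/2+\varepsilon}.$$

The theorem amounts to the bound
$$|\phi(z)|^2\lessapprox T/L.\tag{3}$$
In cases (C) and (S) we fix $z$ in a compact fundamental domain. In case (M) we fix $z=x+iy$ in the standard fundamental domain, and by (F4) **we may assume $y\le L/2$**. In the other two cases we put $y=1$.

## 3. The kernel and the amplifier

Fix a real even Schwartz function $\chi(t)=\int\hat\chi(u)e^{itu}du$ with $\chi(0)=1$ and with $\hat\chi$ supported in $[-\frac14,\frac14]$. Put
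$$h(t)=(\chi(t-T)+\chi(t+T))^2 .$$
Then $h\ge0$ on $\mathbb R\cup i\mathbb R$ and $h(T)\gg1$. By finite propagation speed, the corresponding kernel $k(r)$ is supported in $r\le\frac12$.

Let $\omega$ be the continuous piecewise linear function that equals $0$ on $[0,\rho]\cup[\frac34,\infty)$ and $1$ on $[2\rho,\frac12]$. Put $k_2=\omega k$ and $k_1=k-k_2$, so that $k_1$ is supported in $r\le2\rho$.

**Lemma 1.** *We have $k(r)\ll T(1+Tr)^{-1/2}$. Moreover*
$$k_2(r)=T^{1/2}\operatorname{Re}\big(W(r)e^{iTr}\big)+O(1),$$
*where $W$ is supported in $[\rho,\frac34]$, satisfies $W(r)\ll r^{-1/2}$, and has Lipschitz constant $O(\rho^{-3/2})$.*

*Proof.* We have $k(r)=\int h(t)\varphi_t(r)\,d\mu(t)$, where $\varphi_t$ is the spherical function and $|\varphi_t|\le1$. On $\mathbb H$ the measure is $d\mu=\frac1{2\pi}t\tanh(\pi t)\,dt$ on $t>0$. On $S^2$ it gives mass $t/2\pi$ to each $t\in\frac12+\mathbb Z_{\ge0}$. The range $t<T/2$ is negligible.

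Write $\operatorname{sn}$ for $\sinh$ on $\mathbb H$ and for $\sin$ on $S^2$. As in [BF, §5], we put Legendre's equation in Liouville normal form. The function $Z=(\operatorname{sn}r)^{1/2}\varphi_t(r)$ satisfies
$$Z''+\Big(t^2+\frac1{4r^2}\Big)Z=\psi Z,\qquad \psi(r)=\frac1{4r^2}-\frac1{4\operatorname{sn}^2r},$$
and $\psi$ is bounded on $(0,1]$. Since $Z\sim\sqrt r$ at $0$, variation of constants gives
$$Z(r)=\sqrt rJ_0(tr)+\frac\pi2\int_0^r\sqrt{ru}\,\big(J_0(tu)Y_0(tr)-Y_0(tu)J_0(tr)\big)\psi(u)Z(u)\,du .$$
The functions $\sqrt uJ_0(u)$ and $\sqrt uY_0(u)$ are bounded, so the integral kernel is $O(1/t)$. For large $t$ it follows that $Z\ll t^{-1/2}$, and then that
$$\varphi_t(r)=(r/\operatorname{sn}r)^{1/2}J_0(tr)+O(t^{-3/2})\qquad(0<r\le1).$$
This proves the first claim. The expansion $J_0(u)=(2/\pi u)^{1/2}\cos(u-\frac\pi4)+O(u^{-3/2})$ gives the second, with
$$W(r)=\omega(r)e^{-i\pi/4}\Big(\frac2{\pi\operatorname{sn}r}\Big)^{1/2}\int_{t\ge T/2}\frac{h(t)}{\sqrt{tT}}e^{i(t-T)r}d\mu(t).$$
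The last integral and its $r$-derivative are $O(1)$. ∎

Let $M(n,r)=\#\{\gamma\in\mathcal O(n):d(\gamma z,z)\le r\}$. We use the standard bound
$$\#\{\gamma\in\Gamma:d(\gamma w,w)\le r\}\ll1+r\operatorname{ht}(w)\qquad(r\le2).\tag{4}$$
The treatment of square determinants in the next lemma follows an idea of Harcos and Templier [HT].

**Lemma 2.** *For $r\le1$ and $L\le X\le T$,*
$$\sum_{n\le X^2}M(n,r)\ll X^2+r^2X^4,\qquad \sum_{m\le X}M(m^2,r)\lessapprox X+ryX^2+r^2X^3 .$$

*Proof.* Write $2\gamma=t+v$, where $t=\operatorname{tr}\gamma\ll X$ and $v\in\mathcal O$ has trace zero. The element $\gamma/\sqrt{\operatorname{nr}\gamma}$ moves $z$ by at most $r$. In cases (C) and (S), this confines $v$ to a cylinder of length $O(X)$ and radius $O(rX)$.

In case (M), write $v=\left(\begin{smallmatrix}a&b\\c&-a\end{smallmatrix}\right)$ and conjugate $z$ to $i$. This gives
$$cy\ll X,\qquad a-cx\ll rX,\qquad (b+2ax-cx^2)/y+cy\ll rX .$$
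These conditions leave $O\big((X/y)(1+rX)(1+ryX)\big)$ choices. So in every case there are $O(X+r^2X^3)$ choices of $v$, and the first bound follows.

If $\operatorname{nr}\gamma=m^2$, then $(2m-t)(2m+t)=\operatorname{nr}v$. When $\operatorname{nr}v\ne0$, the divisor bound leaves $\lessapprox1$ choices of $(m,t)$. The element $v=0$ contributes $O(X)$.

Nonzero $v$ of norm zero occur only in case (M). For them the displayed conditions force $cy\ll rX$. There are $O(ryX)$ such $v$ with $c=0$. There are $O(r^2X^2)$ with $c\neq0$, since $(a,c)$ then determines $b$. Each has $O(X)$ choices of $t$. ∎

We use the amplifier of [IS]. Since $\lambda_\phi(p)^2-\lambda_\phi(p^2)=1$, there is $j\in\{1,2\}$ with $\sum_{p\in\mathcal P}|\lambda_\phi(p^j)|\ge|\mathcal P|/2$. Put
$$x_p=\operatorname{sgn}\lambda_\phi(p^j),\qquad \mathsf A=\sum_{p\in\mathcal P}x_p\mathsf T_{p^j},\qquad \mathsf A^2=\sum_nc_n\mathsf T_n .$$
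For a compactly supported radial kernel $\kappa$, define
$$\mathcal B(\kappa)=\sum_n\frac{c_n}{\sqrt n}\sum_{\gamma\in\mathcal O(n)}\kappa(d(\gamma z,z)).$$
By (F2) and positivity, $L^2|\phi(z)|^2\lessapprox\mathcal B(k)$. Hence (3) follows once we show that $\mathcal B(k)\lessapprox LT$.

By (F1), $c_1\ll L$ and $c_n\ll1$ for $n>1$. Apart from $n=1$, the coefficients are supported on $n\asymp L^2$ and, if $j=2$, also on $n=m^2$ with $m\asymp L^2$. We apply Lemmas 1 and 2 and (4), summing over dyadic $r\in[1/T,1]$.

- The term $n=1$ contributes $\ll L(T+T^{1/2}y)\ll LT$ to either $\mathcal B(k)$ or $\mathcal B(k_1)$.
- The terms $n\asymp L^2$ contribute $\ll L^{-1}\sum_r(T/r)^{1/2}(L^2+r^2L^4)\ll LT$ to either.
- By (1), the terms $n=m^2$ with $m\asymp L^2$ contribute to $\mathcal B(k_1)$ at most
$$\lessapprox L^{-2}\sum_{r\le4\rho}(T/r)^{1/2}(L^2+rL^5+r^2L^6)\ll T+T^{1/2}L^3+T^{1/2}\rho^{3/2}L^4\ll LT .$$

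This proves (3) when $j=1$. **From now on $j=2$**, and it remains to bound $\mathcal B(k_2)$.

Put
$$\Xi=\bigsqcup_{p\in\mathcal P}\Gamma\backslash\mathcal O(p^2),\qquad 
\nu=\sum_{p\in\mathcal P}\sum_{\gamma\in\mathcal O(p^2)}\delta_{\gamma z},\qquad 
\nu^*=\sum_{p\in\mathcal P}\frac{x_pL}p\sum_{\gamma\in\mathcal O(p^2)}\delta_{\gamma z},$$
where $\delta_w$ is the point mass at $w$. Both measures are $\Gamma$-invariant, and $|\nu^*|\le\nu$. For $\xi\in\Gamma\backslash\mathcal O(p^2)$ let $a_\xi=x_pL/p\in[-1,1]$.

Quaternion conjugation preserves $\mathcal O(n)$ and inverts the action on $S$. Therefore $\mathsf T_n$ acts in the same way on the two variables of an automorphic kernel. Applying one factor $\mathsf A$ in each variable gives $\mathcal B(k_2)=L^{-2}\mathcal E$, where
$$\mathcal E=\sum_{\xi\in\Xi}a_\xi\int k_2(d(\xi z,w))\,d\nu^*(w).$$
By (1), the theorem is reduced to
$$\mathcal E\lessapprox T^{1/2}L^6Q^{-6}.\tag{5}$$

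## 4. Non-concentration of Hecke points

**Lemma 3.** *If $\operatorname{ht}(w)\le1/r_0$, then $\nu(B(w,r_0))\lessapprox L^3r_0^2$.*

*Proof.* Take a smooth radial function $0\le\Psi\le1$ that equals $1$ for $r\le2r_0$, vanishes for $r\ge3r_0$, and has $\Delta\Psi\ll r_0^{-2}$. Put $k_0=r_0^{-2}\Psi*\Psi$. Then $k_0\ge0$, and $k_0\gg1$ for $r\le r_0$. The kernel $(1+r_0^2\Delta)k_0$ is $O(1)$ and is supported in $r\le6r_0$. The transform $h_0$ of $k_0$ satisfies $0\le h_0\ll r_0^2$ on the spectrum.

By (F2),
$$\nu(B(w,r_0))\ll\int h_0(t_f)\Big(\sum_{p\in\mathcal P}p\,\lambda_f(p^2)\Big)f(z)\overline{f(w)}\,df .$$
The constant function contributes $O(L^3r_0^2)$. For all other $f$, (F3) bounds the inner sum by $\lessapprox L^2(1+r_0^2\Lambda_f)$.

Apply Cauchy–Schwarz, then (F2) for the kernel $(1+r_0^2\Delta)k_0$, and then (4). The nonconstant spectrum contributes
$$\lessapprox L^2(1+r_0y)^{1/2}(1+r_0\operatorname{ht}w)^{1/2}\ll L^{5/2}r_0^{1/2}.$$
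This is at most $L^3r_0^2$, because $Lr_0^3\ge1$. ∎

Write $E^+$ for the $r_0$-neighbourhood of a set $E$. Suppose $\operatorname{ht}(w_0)\ll Q^8$. Integrating Lemma 3 over $w\in E^+$ gives
$$\nu(E)\lessapprox L^3\operatorname{area}(E^+)\qquad\text{for }E\subset B(w_0,1).\tag{6}$$
A dyadic decomposition then gives
$$\int_{\rho/2\le d(w_0,w)\le1}\frac{d\nu(w)}{d(w_0,w)}\lessapprox L^3.\tag{7}$$

In case (M), give row vectors the norm $|(v_1,v_2)|_z=|v_1z+v_2|/\sqrt y$. In this norm $\mathbb Z^2$ has covolume $1$ and minimum $y^{-1/2}$. If $\gamma$ has bottom row $v$, then $\operatorname{Im}\gamma z=\det\gamma/|v|_z^2$. Non-parallel lattice vectors with $|v|_z^2\le Y$ make an angle $\gg1/Y$, so
$$\#\{v\in\mathbb Z^2\text{ primitive}:|v|_z^2\le Y\}\ll1+Y.\tag{8}$$

**Lemma 4.** *We have*
$$\sum_{\xi\in\Xi,\ \operatorname{ht}(\xi z)>Q^8}\nu(B(\xi z,1))\ll L^6Q^{-8}.$$

*Proof.* The sum is empty except in case (M). For $V\ge1$, let $N(V)$ count the $\xi$ with $\operatorname{ht}(\xi z)\ge V$. Such a coset of determinant $p^2$ has a representative with bottom row $gv$, where $v$ is primitive, $g\mid p^2$ and $|v|_z^2\le p^2/(g^2V)$. At most $g$ cosets arise from a given bottom row.

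By (8), the case $g=1$ gives $O(1+L^2/V)$ cosets. The case $g=p$ requires $V\le y$, so it gives $O(p)=O(L^2/V)$ cosets. The case $g=p^2$ is impossible, since $y<p^2$. Summing over $p$ gives $N(V)\ll L+L^3/V$. Also $N(V)=0$ for $V>2L^3$.

If $V\le\operatorname{ht}(w)<2V$, then (4) gives $\nu(B(w,1))\ll VN(V/3)$. So the sum in the lemma is
$$\ll\sum_{\substack{Q^8\le V\le2L^3\\ \text{dyadic}}}V(L+L^3/V)^2\ll L^5+L^6Q^{-8}\ll L^6Q^{-8}.\qquad∎$$

## 5. Covering Hecke points by strings

Call a smooth curve $c:[-H\tau,H\tau]\to S$ *regular* if its speed is $\asymp1$, and its speed and geodesic curvature, together with their first $D$ derivatives, are $O(1)$.

A subset $\mathcal S\subset\Xi$ is a *string* if there are a regular curve $c$ and distinct integers $n_\xi\in[-H,H]$ such that
$$\Gamma\xi z=\Gamma c(n_\xi\tau)\qquad(\xi\in\mathcal S).$$
Any subset of a string is a string.

**Proposition 5.** *After removing $O(L^3Q^{-6})$ elements, $\Xi$ can be partitioned into $O(L^3/H)$ strings.*

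In the proof, a *block* means $H$ consecutive terms of an arithmetic progression in a lattice.

### Proof in case (M)

**Step 1: placing the points on horocycles.** A coset $\Gamma\gamma$ of determinant $p^2$ corresponds to its row lattice $\mathbb Z^2\gamma$. Discard the lattice $p\mathbb Z^2$. Every other row lattice lies in a unique sublattice $\Lambda\subset\mathbb Z^2$ of index $p$.

Fix a shortest vector $v$ of each $\Lambda$, so that $|v|_z^2\le2p/\sqrt3$. This vector is primitive in $\mathbb Z^2$. Otherwise it would lie in $p\mathbb Z^2$, and then $|v|_z^2\ge p^2/y\ge2p$.

For each primitive $v$, fix $\sigma_v\in\Gamma$ with top row $v'$ and bottom row $v$. Then $\Lambda=\langle pv',v\rangle$. Its sublattices of index $p$ are $\langle p^2v',v\rangle$ and $\langle pv'+av,pv\rangle$ for $0\le a<p$. Discard the first of these. So far we have discarded $O(L^2)$ cosets in total.

The remaining cosets are labelled by distinct triples $(v,a,p)$, with
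$$\gamma=\begin{pmatrix}p&a\\0&p\end{pmatrix}\sigma_v,\qquad \gamma z=\sigma_vz+\frac ap .$$
By (8) there are $O(L)$ vectors $v$, and each carries $O(L^2)$ pairs $(a,p)$. Discarding the $v$ with $|v|_z^2<LQ^{-6}$ removes $O(L^3Q^{-6})$ cosets. For the remaining $v$,
$$\eta:=\operatorname{Im}\sigma_vz\in\Big[\frac1{3L},\frac{Q^6}L\Big].$$

**Step 2: choosing a common difference.** Fix $v$. Group the pairs $(a,p)$ by the integer $l\in[0,L)$ with $l/L\le a/p<(l+1)/L$. Each group has $O(L)$ pairs.

Put $\theta_l=l/L+9\eta$. Call $l$ *good* if there are integers $b$ and $1\le q\le\tau L$ with $|\theta_l-b/q|\le1/L$. If $l$ is not good, Dirichlet's theorem gives $|\theta_l-b/q|\le1/(q\tau L)$ for some $b$ and some $q<1/\tau$. The number of such $l$ is
$$\ll\sum_{q<1/\tau}q\cdot\frac1{q\tau}\ll\tau^{-2}=LQ^{-6}.$$
Discarding these groups for all $v$ removes $O(L^3Q^{-6})$ cosets.

For each good $l$ fix $(b,q)$, and multiply it by an integer so that $\tau L/2\le q\le\tau L$. Since $1/L\le3\eta$, every pair in the group satisfies $3\eta\le b/q-a/p\le12\eta$.

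**Step 3: forming the strings.** Partition $\mathbb Z^2$ into blocks with common difference $(b,q)$. Suppose a block contains a pair $(a,p)$ of the group. Its other elements have the form $(a+nb,p+nq)$ with $|n|<H$, and
$$\sigma_vz+\frac{a+nb}{p+nq}=c(n\tau),\qquad c(s)=\sigma_vz+\frac ap+\Big(\frac bq-\frac ap\Big)\frac{\beta s}{1+\beta s},$$
where $\beta=q/(p\tau)\in[\frac14,1]$. Up to an isometry, this curve is $i+\alpha\beta s/(1+\beta s)$ with $3\le\alpha\le12$. It is therefore regular, and the members of the group in this block form a string.

We have $\eta H\tau=o(1/L)$ and $Hq=o(L)$. So the whole block lies in
$$\{(a',m)\in\mathbb Z^2:\ L/2\le m\le3L,\ |a'/m-l/L|\le2/L\}.$$
This set has $O(L)$ elements, so only $O(L/H)$ blocks meet the group. There are $O(L^2)$ choices of $(v,l)$, which gives $O(L^3/H)$ strings. ∎

### Proof in cases (C) and (S)

Fix a Euclidean norm $\|\cdot\|$ on $\mathcal O\otimes\mathbb R$.

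**Step 1: factorisation.** Because $\Gamma$ is cocompact, each coset in $\Gamma\backslash\mathcal O(p)$ has a representative of size $O(\sqrt p)$. By (F1), each $\xi\in\Xi$ therefore has a representative $\bar\alpha\beta$ with
$$\alpha,\beta\in\mathcal O(p),\qquad\|\alpha\|,\|\beta\|\ll\sqrt L .$$
Fix one such pair for each $\xi$. Changing the sign of $\alpha$ if necessary, we may assume $\operatorname{tr}(\bar\alpha\beta)\le0$. Then $u=\beta-\alpha$ has $\operatorname{nr}u\ge2L$. Consequently $\alpha,\beta,u$ have size $\asymp L^{1/2}$, and their inverses have size $\asymp L^{-1/2}$.

Let $g(u)$ be the largest integer dividing $u$ in $\mathcal O$, and put
$$\Lambda_u=\{\mathbf e\in\mathcal O:\operatorname{tr}(\bar u\mathbf e)=0\}.$$
This lattice has rank $3$ and covolume $\asymp\|u\|/g(u)$.

For fixed $u$, the condition $\operatorname{nr}(\alpha+u)=\operatorname{nr}\alpha$ is linear in $\alpha$, and it confines $\alpha$ to one coset of $\Lambda_u$. A coset of a rank $3$ sublattice of $\mathcal O$ of covolume $V$ has $O(R^3/V+R^2)$ points in a ball of radius $R\gg1$. So our coset has $O(Lg(u))$ points of size $O(\sqrt L)$. Moreover
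$$\sum_{0<\|u\|\ll\sqrt L}Lg(u)\ll\sum_gLg\,(\sqrt L/g)^4\ll L^3.\tag{9}$$

**Step 2: two short directions.** Put $E=L^{1/6}Q^{-2}$. Discard the $u$ for which $\Lambda_u$ contains a primitive vector $\mathbf e$ with $\|\mathbf e\|\le E$. For such $u$ we have $u/g(u)\in\Lambda_{\mathbf e}$. Hence the number of discarded $\xi$ is
$$\ll\sum_{g\ll\sqrt L}Lg\sum_{0<\|\mathbf e\|\le E}\Big(\frac{L^{3/2}}{g^3\|\mathbf e\|}+\frac L{g^2}\Big)\ll L^{5/2}E^3+L^2E^4\log L\ll L^3Q^{-6}.$$

For each remaining $u$, let $\mathbf e_1,\mathbf e_2$ realise the first two successive minima of $\Lambda_u$. The angle between them lies in $[\pi/3,2\pi/3]$. Minkowski's second theorem gives $E\|\mathbf e_2\|^2\ll\sqrt L$, so
$$\|\mathbf e_1\|\le\|\mathbf e_2\|\ll L^{1/6}Q=o(\tau\sqrt L).$$
Replace each $\mathbf e_i$ by an integer multiple of length $\asymp\tau\sqrt L$.

**Step 3: a regular curve through each point.** Given a pair $(\alpha,\beta)$ with difference $u$, define for $|s|\le H\tau$
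$$\gamma_i(s)=(\alpha+s\mathbf e_i/\tau)^{-1}(\beta+s\mathbf e_i/\tau)=1+(\alpha+s\mathbf e_i/\tau)^{-1}u .$$
Since $\mathbf e_i\in\Lambda_u$, the element $\gamma_i(s)$ has reduced norm $1$. It and its derivatives of any fixed order are $O(1)$. Also
$$\gamma_i(0)^{-1}\gamma_i'(0)=-\beta^{-1}\mathbf e_i\alpha^{-1}u/\tau .$$

The linear map $\mathbf e\mapsto\beta^{-1}\mathbf e\,\alpha^{-1}u$ multiplies all lengths by $\asymp L^{-1/2}$. So these two Lie algebra elements have length $\asymp1$, and the angle between them is bounded away from $0$ and $\pi$. The Lie algebra of the stabiliser of $z$ is a line, so at least one of the two is at distance $\gg1$ from it. For that index $i$, the curve $c(s)=\gamma_i(s)z$ has $|c'(0)|\asymp1$. It is regular because $H\tau=o(1)$.

**Step 4: forming the strings.** Assign such an index $i$ to each pair, and group the pairs by $(u,i)$. Partition the relevant coset of $\Lambda_u$ into blocks with common difference $\mathbf e_i$.

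The pair $(\alpha+n\mathbf e_i,\beta+n\mathbf e_i)$ gives the point $c(n\tau)$. So the members of a group whose first entries lie in one block form a string. Any block that occurs lies in a ball of radius $O(\sqrt L)$ about $0$, so each group needs $O(Lg(u)/H)$ blocks. Now (9) completes the proof. ∎

## 6. Cancellation along a string

**Proposition 6.** *Let $c$ be a regular curve with $\operatorname{ht}(c(0))\ll Q^8$, and let $a_n\in[-1,1]$. Then*
$$\int\Big|\sum_{|n|\le H}a_nk_2\big(d(c(n\tau),w)\big)\Big|\,d\nu(w)\lessapprox T^{1/2}L^3HQ^{-6}.$$

*Proof.* Put $w_0=c(0)$ and $\Omega=\{w:\rho/2\le d(w_0,w)\le1\}$. The integrand vanishes outside $\Omega$, and $\nu(\Omega)\lessapprox L^3$ by (6). Define
$$\Sigma(w)=\sum_{|n|\le H}a_ne^{iTd(c(n\tau),w)}.$$
Since $H\tau\rho^{-3/2}\le Q^{-6}$, Lemma 1 lets us freeze the amplitude at $n=0$ with an acceptable error. It therefore suffices to prove
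$$\int_\Omega|W(d(w_0,w))|\,|\Sigma(w)|\,d\nu(w)\lessapprox L^3HQ^{-6}.\tag{10}$$

**Step 1: derivatives of the phase.** Fix $w\in\Omega^+$. Let $r(s)=d(c(s),w)$, and let $\theta(s)$ be the angle at $c(s)$ from $c'(s)$ to the direction of $w$. Put $u=\coth r$ on $\mathbb H$ and $u=\cot r$ on $S^2$, so that $u\asymp1/r$. Let $v$ and $\varkappa$ be the speed and geodesic curvature of $c$. The formulas for the gradient and Hessian of the distance function give
$$r'=-v\cos\theta,\qquad\theta'=v(u\sin\theta-\varkappa),\qquad u'=v(u^2\mp1)\cos\theta,$$
with the upper sign on $\mathbb H$.

By induction, for $1\le j\le D+1$ the derivative $r^{(j)}$ is a polynomial in $u,\cos\theta,\sin\theta$ with bounded coefficients and of degree $j-1$ in $u$. In particular
$$r^{(j)}(s)\ll\rho^{1-j}.\tag{11}$$
The coefficient of $u^{j-1}$ is $v^jg_j(\theta)$, where $g_1=-\cos\theta$ and
$$g_{j+1}=(j-1)\cos\theta\,g_j+\sin\theta\,g_j' .$$
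Let $P_n$ be the Legendre polynomials. Legendre's equation and the identity $P_{n+1}'(x)=xP_n'(x)+(n+1)P_n(x)$ give
$$g_j(\theta)=(j-2)!\,\sin^2\theta\;P_{j-1}'(\cos\theta)\qquad(j\ge2).$$
Thus every zero of $g_D$ has multiplicity at most $2$.

Put $G(w)=r^{(D)}(0)$. From now on $r,\theta,u$ denote the values at $s=0$, so that $(r,\theta)$ are polar coordinates for $w$ about $w_0$. On $\Omega^+$ we have
$$G\ll\rho^{1-D},\qquad|\nabla G|\ll\rho^{-D},\qquad|\nabla\partial_rG|\ll\rho^{-D-1}.\tag{12}$$

**Step 2: the degenerate set.** Let
$$\Omega_0=\{w\in\Omega:|\partial_rG|\le Q^{-8D}\},\qquad\Omega_1=\Omega\setminus\Omega_0 .$$
By (2), $r_0\rho^{-D-1}=o(Q^{-8D})$. So (12) gives $|\partial_rG|\le2Q^{-8D}$ on $\Omega_0^+$ and $|\partial_rG|\ge\frac12Q^{-8D}$ on $\Omega_1^+$.

Outside a set of angles of measure $O(Q^{-8})$, we have $|g_D(\theta)|\ge Q^{-16}$. For such $\theta$, factor the polynomial $\partial_uG$ over $\mathbb C$. Since $|du/dr|\gg1$,
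$$|\partial_rG|\gg Q^{-16}\prod_{i=1}^{D-2}|u-u_i(\theta)| .$$
A point of $\Omega_0^+$ on this ray therefore has $|u-u_i(\theta)|\ll Q^{-8}$ for some $i$. It follows that $\operatorname{area}(\Omega_0^+)\ll Q^{-8}$.

We have $W\ll Q^2$ and $\Sigma\ll H$. By (6), the contribution of $\Omega_0$ to (10) is $\lessapprox L^3HQ^{-6}$, as required.

**Step 3: the top Taylor coefficient is spread out.** Let $I$ be an interval, and let $E=\{w\in\Omega_1:G(w)\in I\}$. On $E^+$, the values of $G$ lie in an interval of length $|I|+O(r_0\rho^{-D})$, and $|\partial_rG|\ge\frac12Q^{-8D}$. Each ray splits into $O(1)$ intervals on which $G$ is monotone. Integrating along rays and using (6) gives
$$\nu\{w\in\Omega_1:G(w)\in I\}\lessapprox L^3Q^{8D}\big(|I|+r_0Q^{4D}\big).\tag{13}$$

For real $|n|\le H$, Taylor's theorem and (11) give
$$\frac T{2\pi}d(c(n\tau),w)=\sum_{j=0}^D\alpha_j(w)n^j+R_w(n).$$
By (1), the remainder and the top coefficient satisfy
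$$R_w'(n)\ll T\rho^{-D}\tau^{D+1}H^D\ll\frac1H,\qquad\alpha_D(w)=\frac{Q^{2D}}{2\pi D!}G(w)\ll Q^{6D}.$$

Fix $\vartheta_D\in\mathbb R$. The condition $\|\alpha_D(w)-\vartheta_D\|_{\mathbb R/\mathbb Z}\le H^{-D}$ confines $G(w)$ to $O(Q^{6D})$ intervals. Each has length
$$\ll Q^{-2D}H^{-D}\asymp T^{-1/(D+1)}Q^{4D}.$$
Put $m=D(D+1)$. Then (13) and (2) give, uniformly in $\vartheta_D$,
$$\nu\{w\in\Omega_1:\|\alpha_D(w)-\vartheta_D\|_{\mathbb R/\mathbb Z}\le H^{-D}\}\lessapprox L^3Q^{18D}\big(T^{-1/(D+1)}+r_0\big)\ll L^3Q^{-6m}.\tag{14}$$

**Step 4: the mean value theorem.** This step adapts Vinogradov's method as presented in [HB, §2], with $w$ as the averaging variable. For $\vartheta\in(\mathbb R/\mathbb Z)^D$ put
$$F(\vartheta)=\max_J\Big|\sum_{n\in J}a_ne(\vartheta_1n+\dots+\vartheta_Dn^D)\Big|,$$
where $J$ runs over subintervals of $[-H,H]$. Completing the sum removes the maximum at the cost of a factor $O(\log H)$ in the $L^m$ norm. So (F5) gives $\int F^m\,d\vartheta\lessapprox H^{m/2}$.

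Let $\mathcal U(w)$ be the box of $\vartheta$ with $\|\alpha_j(w)-\vartheta_j\|_{\mathbb R/\mathbb Z}\le H^{-j}$ for $1\le j\le D$. Its volume is $\asymp H^{-m/2}$. Partial summation gives $|\Sigma(w)|\ll F(\vartheta)$ for every $\vartheta\in\mathcal U(w)$. Hence
$$|\Sigma(w)|^m\ll H^{m/2}\int_{\mathcal U(w)}F(\vartheta)^m\,d\vartheta .$$
Integrate over $w\in\Omega_1$, interchange the integrals, and apply (14). This gives
$$\int_{\Omega_1}|\Sigma|^m\,d\nu\lessapprox L^3\,(HQ^{-6})^m .$$

Finally, (7) gives $\int_\Omega|W(d(w_0,w))|^2\,d\nu\lessapprox L^3$. By Hölder's inequality, the contribution of $\Omega_1$ to (10) is at most
$$\Big(\int_\Omega|W|^2d\nu\Big)^{1/2}\nu(\Omega)^{1/2-1/m}\Big(\int_{\Omega_1}|\Sigma|^md\nu\Big)^{1/m}\lessapprox L^3HQ^{-6}.\qquad∎$$

## 7. Proof of the theorem

We prove (5) by splitting $\Xi$ into three parts.

1. **The elements with $\operatorname{ht}(\xi z)>Q^8$.** Since $k_2\ll T^{1/2}Q^2$, Lemma 4 bounds their contribution by $O(T^{1/2}L^6Q^{-6})$.

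2. **The other elements removed in Proposition 5.** There are $O(L^3Q^{-6})$ of them. By Lemma 1 and (7), each contributes $\lessapprox T^{1/2}L^3$.

3. **The remaining elements.** They form $O(L^3/H)$ nonempty strings, and each corresponding curve has $\operatorname{ht}(c(0))\ll Q^8$. Since $\nu^*$ is $\Gamma$-invariant, we may replace each $\xi z$ by $c(n_\xi\tau)$. Apply Proposition 6 with $a_{n_\xi}=a_\xi$ and all other $a_n=0$. Each string contributes $\lessapprox T^{1/2}L^3HQ^{-6}$.

Each of the three parts is therefore $\lessapprox T^{1/2}L^6Q^{-6}$. This proves (5), and hence (3). Uniformly in $z$,
$$|\phi(z)|^2\lessapprox T/L=T^{5/6-2\delta}.\qquad∎$$
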